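\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Cov}{\mathrm{Cov}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Prophet Secretary with and without the Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the prophet secretary problem, independent values arrive in random order and at most one can be kept. Feng, Jin, Wu, and Xiang obtained a competitive ratio of $0.6902$ knowing only the number of values and their expected maximum. Li subsequently announced $0.7005$, the largest ratio claimed so far even with known distributions. We prove a ratio of $0.703$ in the mean-only model, using one linear threshold for the best value so far and another for the second best. When the distributions are known, we prove a ratio of $0.716$ with non-adaptive thresholds, against a known upper bound of $0.7235$. Both proofs end in a few one-variable inequalities that can be checked by hand.
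\end{abstract}

\section{Introduction}

Independent nonnegative values $X_1,\ldots,X_n$ are shown one at a time to an algorithm, which may keep one of them and cannot return to a value it has passed. A prophet inequality compares its expected reward with $\E[X^*]$, where $X^*=\max_iX_i$. The best ratio is $1/2$ for a fixed order~\cite{KS} and about $0.745$ for i.i.d.\ values~\cite{CFHOV}. For a uniformly random order, known as \emph{prophet secretary}, it is unknown.

Feng, Jin, Wu, and Xiang~\cite{FJWX} showed that a decreasing threshold depending only on $\E[X^*]$ achieves $0.6902$ for prophet secretary. This exceeded the best ratio then known with full information. They also showed that such thresholds cannot exceed $0.694451$. Li~\cite{Li} then announced $0.7005$ for an adaptive mean-only rule. No algorithm can exceed $0.7235$, even if it knows the distributions~\cite{GMS}. How much of the remaining gap can be closed with the mean alone, and how much with the distributions?

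\subsection{Our Results}

Our first result is in the information model of~\cite{FJWX}. The algorithm remembers the two largest values it has seen.

\begin{theorem}\label{thm:mean}
There is an algorithm for prophet secretary that knows only $n$ and $\E[X^*]$ and satisfies, for every $n$,
\[
 \E[\ALG]\ge0.703\cdot\E[X^*].
\]
\end{theorem}

Our second result uses the distributions, but needs no memory. Its guarantee holds for each variable and value separately. Let $i^*$ be the first index attaining $X^*$.

\begin{theorem}\label{thm:full}
For every input with known distributions, there are $\rho\ge0.716$ and a non-adaptive algorithm, with one nonincreasing threshold function per variable, such that
\[
 \PP(i\text{ is accepted}\mid X_i)=\rho\cdot\PP(i^*=i\mid X_i)\qquad\text{for every }i.
\]
In particular, $\E[\ALG]\ge0.716\cdot\E[X^*]$.
\end{theorem}

Table~\ref{tab} compares the guarantees. We do not determine the optimal ratio in either model. With full information, the gap shrinks from $0.023$ to $0.0075$.

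\begin{table}[ht]
\centering
\caption{Competitive ratios for prophet secretary.}\label{tab}
\begin{tabular}{lccc}
\toprule
Information & Earlier work & This work & Upper bound\\
\midrule
$\E[X^*]$ & $0.6902$~\cite{FJWX}, $0.7005$~\cite{Li} & $\mathbf{0.703}$ & $0.7235$~\cite{GMS}\\
Full distributions & $0.688$~\cite{CHLT}, and the row above & $\mathbf{0.716}$ & $0.7235$~\cite{GMS}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our Techniques}

Both analyses track the time that remains when the algorithm stops, since this is the probability of missing a rare large value.

\paragraph{Paying for a covariance.}
The loss of our mean-only algorithm is bounded by an average of losses on deterministic inputs plus a covariance between the maximum and the remaining time. This covariance works against the algorithm, because large values cause early stopping. Using independence, we bound it in terms of the effect of deleting the largest value. What remains is an inequality about deterministic lists, which we prove by inserting the values from largest to smallest.

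\paragraph{Balancing acceptance against time.}
With full information, a fixed point gives thresholds under which every variable is accepted $\rho$ times as often as it is the maximum, and the expected stopping time is also $\rho$. Log-concavity of survival probabilities bounds each variable's share of the remaining time by two moments of its acceptance probability. One quadratic inequality for the prophet then gives $\rho\ge0.716$.

\subsection{Related Work}

\paragraph{Random arrival.}
The ratio $1-1/e$ of~\cite{EHLM,EHKS} was first exceeded in~\cite{ACK}. It was then raised to $0.669$~\cite{CSZ}, $0.6724$~\cite{Harb}, and $0.688$~\cite{CHLT}.

\paragraph{Mean-only algorithms.}
Our accounting of large values by the expected stopping time follows~\cite{FJWX}. Three further ideas come from Li~\cite{Li}: testing the rank of an arrival, monotonicity of the stopping time under deletion, and reducing to deterministic inputs. The reduction in~\cite{Li} discards the covariance above by citing Harris's inequality. As far as we can see, that inequality makes the covariance nonnegative, which is the opposite of the sign needed. We do not use that step; Lemma~\ref{lem:cov} takes its place.

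\paragraph{Item-wise guarantees.}
Accepting each variable in proportion to its chance of being the maximum is the sufficient condition used in~\cite{CHLT}. For order selection it is implicit in~\cite{PT22,BC} and explicit in the $0.745$-competitive algorithm of Peng and Tang~\cite{PT26}. In those three works the algorithm also designs the arrival times, which it cannot do here.

\section{Preliminaries}

We normalize $\E[X^*]=1$ and write $x^+=\max\{x,0\}$. Variable $i$ arrives at an independent uniform time $t_i\in[0,1]$. An algorithm that knows $n$ can simulate these times by sorting $n$ uniform samples. We write $\ALG$ for the reward and $\tau$ for the acceptance time, with $\ALG=0$ and $\tau=1$ if nothing is accepted.

In Section~\ref{sec:mean}, equal values are ordered by independent uniform labels. An arrival has \emph{rank} $k$ if it is the $k$-th largest seen so far. The pairs (value, label) have no atoms, so the quantile $U$ of the largest pair in its own distribution is uniform on $[0,1]$. The maximum $X^*$ is a nondecreasing function of $U$, and the event $U\le u$ says that every pair lies below a fixed level.

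\section{Mean-only Prophet Secretary}\label{sec:mean}

Define the \emph{window} of a value $x$ by
\[
 L(x)=\min\Big\{1,\frac{(x-0.1)^+}{0.65}\Big\}.
\]
The algorithm accepts the first arrival whose value $x$, time $t$, and rank $k$ satisfy
\[
 k\le2\qquad\text{and}\qquad 1-t<L(x)/k.
\]
Thus the threshold for rank $k\in\{1,2\}$ is $0.1+0.65k(1-t)$.

\subsection{Characterizing the Expected Reward}

Let $x_1\ge\cdots\ge x_n$ be the realized values, sorted and capped at $0.75$. Averaging over arrival times only, let $R$ be the expected capped reward and $D$ the expectation of $1-\tau$. Let $D^-$ be the latter quantity after the largest variable is deleted, and put $\Delta=D-D^-$.

\begin{lemma}\label{lem:mono}
Deleting a variable does not increase $D$. In particular, $\Delta\ge0$.
\end{lemma}
\begin{proof}
Fix $t\in(0,1)$. Let $L'\ge L''$ be the windows of the two largest variables arriving in $[0,t]$, with a missing window read as zero. We claim that $\tau>t$ exactly when these two arrive by times $1-L'$ and $1-L''/2$, respectively.

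The conditions are necessary, since the two variables have rank $1$ and rank at most $2$ on arrival. Suppose they hold. A variable accepted by time $t$ arrives after $1-L'$, so its rank is at least $2$. It must then arrive after $1-L''/2$, so its rank is at least $3$, a contradiction.

Given the set of arrivals in $[0,t]$, the probability of $\tau>t$ is therefore
\[
 \min\{1,(1-L')/t\}\cdot\min\{1,(1-L''/2)/t\}.
\]
Deletion cannot increase $L'$ or $L''$. Integrate over $t$.
\end{proof}

\begin{lemma}\label{lem:reward}
We have $1-\E[\ALG]\le\E[x_1-R+(1-x_1)D]+\Cov(x_1,D)$.
\end{lemma}
\begin{proof}
A variable $X_i>0.75$ is accepted exactly when it arrives before the run without it stops. By Lemma~\ref{lem:mono} and independence, this has probability at least $1-\E[D]$, given $X_i$. Also,
\[
 \sum_i\E[(X_i-0.75)^+]\ge\E[(X^*-0.75)^+]=1-\E[x_1].
\]
Hence $\E[\ALG]\ge\E[R]+(1-\E[x_1])(1-\E[D])$, which rearranges to the claim.
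\end{proof}

\subsection{From the Covariance to a Pointwise Guarantee}

\begin{lemma}\label{lem:cov}
For every real $m$,
\[
 \Cov(x_1,D)\le\E\Big[(x_1-m)\Delta+\tfrac14\big((\Delta-2(x_1-m))^+\big)^2\Big].
\]
\end{lemma}
\begin{proof}
Write $x_1=f(U)$ and $g(u)=\E[D\mid U=u]$. Let $\bar f(u)$ and $\bar g(u)$ be the averages of $f$ and $g$ over $[0,u]$. Integrating $(u\bar f\bar g)'=fg-(f-\bar f)(g-\bar g)$ gives the classical identity for Hardy averages,
\[
 \Cov(x_1,D)=\int_0^1(f-\bar f)(g-\bar g)\,du.
\]
Given $U=u$ and the index of the largest variable, the other variables have the same joint law as they have given $U\le u$. Lemma~\ref{lem:mono} therefore gives $\E[D^-\mid U=u]\le\bar g(u)$. Put $z=(m-\bar f)^+$. Since $0\le f-\bar f\le f-m+z$ and $\Delta\ge0$,
\[
 \Cov(x_1,D)\le\E[(x_1-m+z(U))\Delta].
\]
Next, $(uz^2)'=z^2-2z(f-\bar f)=-z^2-2z(f-m)$, and its integral is $z(1)^2\ge0$. Adding this integral to the right side yields
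\[
 \Cov(x_1,D)\le\E\big[(x_1-m)\Delta+z(U)(\Delta-2(x_1-m))-z(U)^2\big].
\]
Maximize the integrand over $z(U)\ge0$.
\end{proof}

Set $m=0.515$ and $h=1-m=0.485$. Lemmas~\ref{lem:reward} and~\ref{lem:cov} give $1-\E[\ALG]\le\E[\Gamma]$, where
\begin{equation}\label{eq:Gamma}
 \Gamma=x_1-R+hD-(x_1-m)D^-+\tfrac14\big((\Delta-2(x_1-m))^+\big)^2.
\end{equation}
It remains to bound $\Gamma$ for every deterministic list.

\subsection{Inserting the Values One at a Time}

Write $L_j=L(x_j)$ and $\ell_j=1-L_j$, with $L_2=0$ if $n=1$. Put $y_1=m$ and $y_j=x_j$ for $j\ge2$. For $i<j$, let $\bar y_{ij}$ be the average of the $y_k$ with $k<j$ and $k\ne i$, where $\bar y_{12}=0$. For $j\ge2$, define
\begin{align*}
 A_j&=\frac{L_j^j}{j(j-1)}\sum_{i<j}(y_i-y_j)+\frac{hL_j^{j+1}}{j(j+1)},\\
 C_j&=\sum_{i<j}\ell_i\left(\frac{(L_j/2)^{j-1}}{j-1}(\bar y_{ij}-y_j)+\frac{h(L_j/2)^j}{j(j-1)}\right).
\end{align*}

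\begin{lemma}\label{lem:insert}
We have
\begin{align*}
 x_1-R+hD-(x_1-m)D^-&=x_1\ell_1+\frac{hL_1^2}{2}+\sum_{j\ge2}(A_j+C_j),\\
 \Delta&\le\frac{L_1^2}{2}-\frac{L_2^2}{2}+\frac{L_2^3}{6}+\frac{\ell_1L_2^2}{8}.
\end{align*}
\end{lemma}
\begin{proof}
The largest variable is accepted if it arrives after $\ell_1$ and before the run without it stops. That run never stops before $\ell_1$, so the probability is $L_1-D^-$. Let $\widetilde R$ be the expected reward when the decisions are unchanged but variable $j$ pays $y_j$. The first left side then equals $x_1-(x_1-m)L_1+hD-\widetilde R$.

For the largest variable alone, $hD-\widetilde R=hL_1^2/2-mL_1$. Now add variable $j$ to variables $1,\ldots,j-1$. Their ranks do not change, so the outcome changes only if $j$ is accepted. Suppose that it arrives at time $1-u$.
\begin{itemize}
\item It is accepted with rank $1$ if $u<L_j$ and all the others arrive later, which has probability $u^{j-1}$. Without $j$, the first of them would be accepted. The expected change in $hD-\widetilde R$ is $\frac1{j-1}\sum_{i<j}y_i-y_j+hu/j$.
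\item It is accepted with rank $2$ if $u<L_j/2$, some $i<j$ arrives by time $\ell_i$, and the rest arrive after $j$. For each $i$ this has probability $\ell_iu^{j-2}$. Without $j$, the first of the rest, if any, would be accepted. The expected change is $\bar y_{ij}-y_j+hu/(j-1)$.
\end{itemize}
Integrating over $u$ gives $A_j$ and $C_j$, which proves the identity.

The terms multiplied by $h$ are the contributions to $D$. For $j\ge3$, variable $j$ contributes to $D$ and $D^-$, respectively,
\[
 \frac{L_j^{j+1}}{j(j+1)}+\frac{(L_j/2)^j}{j(j-1)}\sum_{i=1}^{j-1}\ell_i
 \qquad\text{and}\qquad
 \frac{L_j^{j}}{j(j-1)}+\frac{(L_j/2)^{j-1}}{(j-1)(j-2)}\sum_{i=2}^{j-1}\ell_i.
\]
The first is at most the second, since $\ell_1\le\ell_2$ and $L_j\le1$. Keeping only $j=1,2$ gives the bound on $\Delta$.
\end{proof}

The next lemma removes all variables after the second. Its proof is in Appendix~\ref{app:mean}.

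\begin{lemma}\label{lem:tail}
With $L=L_2$, we have
\[
 \sum_{j\ge3}A_j\le0.0692L^3-0.0333L^4+0.0186L^5+0.0258L^6
\]
and
\[
 \sum_{j\ge3}C_j\le\begin{cases}0.0103L,&L\le1/2,\\0.01L-0.001,&L\ge1/2.\end{cases}
\]
\end{lemma}

\subsection{Verifying the Pointwise Guarantee}

\begin{lemma}\label{lem:point}
Every list satisfies $\Gamma\le0.297$.
\end{lemma}
\begin{proof}
If $x_1<0.1$, nothing is accepted and $\Gamma=x_1+(m-x_1)^2<0.273$. Otherwise write $\ell=\ell_1$ and $L=L_2$, so that $x_1=0.75-0.65\ell$ and $\ell\le1-L$. By~\eqref{eq:Gamma} and Lemma~\ref{lem:insert},
\begin{equation}\label{eq:two}
 \Gamma\le F+\tfrac14\big((\psi-\eta)^+\big)^2+P-\ell Q+\sum_{j\ge3}(A_j+C_j),
\end{equation}
where $P=A_2$, $-\ell Q=C_2$, and explicitly
\begin{gather*}
 F=0.2425+0.265\ell-0.4075\ell^2,\qquad \psi=0.03+0.3\ell+0.5\ell^2,\\
 \eta=\frac{L^2}{2}-\frac{L^3}{6}-\frac{\ell L^2}{8},\qquad
 P=0.2075L^2-\frac{293}{1200}L^3,\qquad Q=0.05L+0.264375L^2.
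\end{gather*}

\paragraph{Case $L\le1/2$.}
We have $\eta\ge L^2/3$ because $\ell\le1-L$, and $\psi\ge0.54\ell$. Thus
\[
 F+\tfrac14\big((\psi-\eta)^+\big)^2-\ell Q\le F_1(\ell)-\ell Q_1+L^4/36,
\]
where $Q_1=Q+0.09L^2$ and
\[
 F_1(\ell)=F+\psi^2/4=0.242725+0.2695\ell-0.3775\ell^2+0.075\ell^3+0.0625\ell^4.
\]
The derivative $F_1'$ is convex. It lies in $(0,0.0002)$ at $0.445$, and is negative at $0.446$ and at $1$. Since $F_1(0.445)=0.296958\ldots$, we have $F_1<0.297$ on $[0,1]$. Using $\ell(\ell-0.36)^2\ge0$, we also obtain
\[
 F_1'(\ell)-\frac{0.435-\ell}{2}\ge0.052-0.2874\ell+0.405\ell^2>0.
\]
Therefore $F_1(\ell)\le0.297-\frac14((0.435-\ell)^+)^2$, and so
\[
 F_1(\ell)-\ell Q_1\le0.297-0.435Q_1+Q_1^2.
\]
Substituting this and Lemma~\ref{lem:tail} into~\eqref{eq:two}, and rounding coefficients up, gives
\[
 \Gamma\le0.297+L\big(-0.01145+0.0559L-0.1395L^2+0.1201L^3+0.0186L^4+0.0258L^5\big).
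\]
The bracket is increasing, since $0.0559-0.279L+0.3603L^2$ has negative discriminant. At $L=1/2$ it is below $-0.001$.

\paragraph{Case $L\ge1/2$.}
Here $\ell\le1/2$, and $\eta\ge5/48-\ell/32$ because $\eta$ increases with $L$. Hence $\psi-\eta\le0.435\ell$; by convexity of $\psi$ it suffices to check $\ell=0$ and $\ell=1/2$. It follows that
\[
 F+\tfrac14\big((\psi-\eta)^+\big)^2-\ell Q
 \le0.2425+(0.265-Q)\ell-0.36\ell^2\le0.2425+\frac{(0.265-Q)^2}{1.44}.
\]
With Lemma~\ref{lem:tail}, this gives $\Gamma\le p(L)$ for
\[
 p(L)=0.29027-0.0084L+0.11194L^2-0.1566L^3+0.01524L^4+0.0186L^5+0.0258L^6.
\]
The function $p''$ is convex, and negative at $0.5$ and $0.54$. So on $[1/2,1]$, $p$ is concave on an initial interval containing $0.54$, and convex afterwards. Since $p(0.54)<0.29651$ and $0<p'(0.54)<0.0002$, the tangent there gives $p<0.2967$ on the concave part. Finally, $p(1)=0.29685$ handles the convex part.
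\end{proof}

We conclude that $\E[\ALG]\ge1-\E[\Gamma]\ge0.703$, which proves Theorem~\ref{thm:mean}.

\section{Prophet Secretary with Known Distributions}\label{sec:full}

This section is independent of Section~\ref{sec:mean}. Let $Y_i=\PP(i^*=i\mid X_i)$, a nondecreasing function of $X_i$. Our bound on $\rho$ uses only two facts about these probabilities.

\begin{lemma}\label{lem:moments}
We have $\sum_i\E[Y_i]=1$ and $\sum_i\big(2\E[Y_i^2]-\E[Y_i]^2\big)\le1$.
\end{lemma}
\begin{proof}
The first claim is clear. For the second, take an independent copy $(X_i',Y_i')_i$ of the input. Index $i$ is the first maximizer of $\max\{X_j,X_j'\}$ with probability $\E[\max\{Y_i,Y_i'\}^2]$. These probabilities sum to one, and $\max\{y,y'\}^2\ge y^2+y'^2-yy'$ for $y,y'\ge0$.
\end{proof}

\subsection{Balanced Thresholds}

We give each variable an eligibility time $T_i\in[0,1]$, a nonincreasing function of $X_i$, and accept the first variable with $t_i>T_i$. This is a non-adaptive threshold rule. Define
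\begin{equation}\label{eq:s}
 s_i(t)=1-\E[(t-T_i)^+],\qquad S_i(t)=\prod_{j\ne i}s_j(t),\qquad B_i(t)=\int_t^1S_i(u)\,du.
\end{equation}
The probability of no acceptance by time $t$ is $\prod_js_j(t)$. Given $X_i$, variable $i$ is accepted with probability $B_i(T_i)$.

\begin{lemma}\label{lem:fixed}
There are eligibility times such that $B_i(T_i)=\rho Y_i$ for every $i$, where $\rho=\E[\tau]$.
\end{lemma}
\begin{proof}
Consider all $n$-tuples of nonincreasing $1$-Lipschitz functions $s_i$ on $[0,1]$ with $s_i(0)=1$. They form a compact convex set in the uniform norm. For such a tuple, define $S_i$ and $B_i$ as in~\eqref{eq:s}, and put $\rho=\int_0^1\prod_js_j$.

Since $s_j(t)\ge1-t$, the function $B_i$ decreases strictly from $B_i(0)\ge\rho$ to $0$. So $T_i=B_i^{-1}(\rho Y_i)$ is well defined and nonincreasing in $X_i$. For each value of $Y_i$, it depends continuously on the tuple. By bounded convergence, the map to the tuple $(1-\E[(t-T_i)^+])_i$ is continuous. Schauder's theorem gives a fixed point.
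\end{proof}

Fix these times and put $\varepsilon=1-\rho$. Then $\varepsilon$ is both $\E[1-\tau]$ and the probability of accepting nothing. Suppose for contradiction that $\rho<0.716$, so that $\varepsilon>0.284$.

\subsection{The Remaining Time Charged to One Variable}

Fix $i$, and write $Z=\rho Y_i$, $w=\E[Z]$, and $V=\E[Z^2]/2$. Note that $w^2/2\le V\le0.358w$. Let
\[
 c_i=\E[(1-\tau)\cdot\mathbf 1(i\text{ is accepted})].
\]

We change variables from $t$ to $z=B_i(t)$. Put $r(z)=S_i(t)$, and $r(z)=1$ for $z\ge B_i(0)$. Each $s_j$ is concave, so $S_i$ is log-concave. Thus $r'(z)=-S_i'(t)/S_i(t)$ is nonnegative and nonincreasing in $z$. Hence $r$ is nondecreasing and concave, with $r(0)\ge\varepsilon$. Define
\begin{gather*}
 N(z)=\frac1{r(z)}-1,\qquad \nu(z)=\int_0^zN(u)\,du,\\
 I=\E[\nu(Z)],\qquad G=\E[Z\nu(Z)],\qquad J=\E\Big[\int_0^ZzN(z)\,dz\Big].
\end{gather*}
Since $1-t=z+\nu(z)$, we have
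\begin{equation}\label{eq:cost}
 c_i=\E\Big[\int_0^Z(z+\nu(z))\,dz\Big]=V+G-J.
\end{equation}

\paragraph{First inequality.}
Using $\rho=\int_0^1s_iS_i$, we get
\[
 B_i(0)-\rho=\E\Big[\int_{T_i}^1(t-T_i)S_i(t)\,dt\Big]=\E[(1-T_i)Z]-c_i=V+J.
\]
The maximum of $\nu$ is therefore $1-B_i(0)=\varepsilon-V-J$. Consequently,
\begin{equation}\label{eq:first}
 G+wJ\le w(\varepsilon-V).
\end{equation}

\paragraph{Second inequality.}
Concavity of $r$ enters through the following lemma, proved in Appendix~\ref{app:full}.

\begin{lemma}\label{lem:shape}
Every positive nondecreasing concave function $r$ on $[0,\infty)$ satisfies
\[
 \int_0^{7\xi/2}\frac{2\xi-z}{r(z)}\,dz\le\frac{1.1\,\xi^2}{r(0)}\qquad\text{for all }\xi\ge0.
\]
\end{lemma}

Let $k=31/8$, so that $1.1/\varepsilon<k$. We have $\varepsilon=s_i(1)r(0)$ and $s_i(1)=1-w-I$. Take $\sigma\in[0,2/7]$ and $\xi=\sigma Z$. As $N\ge0$ and $7\xi/2\le Z$,
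\[
 \int_0^Z(2\xi-z)N(z)\,dz\le\int_0^{7\xi/2}(2\xi-z)N(z)\,dz
 \le\xi^2\Big(\frac{1.1}{r(0)}-\frac78\Big)\le\xi^2(3-kw-kI).
\]
Taking expectations gives $2\sigma G-J\le2\sigma^2V(3-kw-kI)$. The ratio $\nu(z)/z$ is nonincreasing, so Chebyshev's integral inequality for the size-biased law of $Z$ gives $wG\le2VI$. With $\kappa=2\sigma+k\sigma^2w\in[0,1]$, we obtain
\begin{equation}\label{eq:second}
 \kappa G-J\le2\sigma^2(3-kw)V.
\end{equation}

\paragraph{Combining the inequalities.}
Multiply~\eqref{eq:first} by $1-\kappa$ and~\eqref{eq:second} by $1+w$, and add:
\begin{equation}\label{eq:combined}
 (1+w\kappa)(G-J)\le(1-\kappa)w(\varepsilon-V)+2(1+w)\sigma^2(3-kw)V.
\end{equation}
The choice of $\sigma$ is an elementary calculation, also given in Appendix~\ref{app:full}.

\begin{lemma}\label{lem:sigma}
For every $w\in[0,0.716]$ there is $\sigma\in[0,2/7]$ such that, for all $V\in[w^2/2,0.358w]$,
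\[
 (1-\kappa)w(0.284-V)+2(1+w)\sigma^2(3-kw)V\le(1+w\kappa)(0.1818w+0.2V-0.3w^2).
\]
\end{lemma}

\subsection{Summing over the Variables}

By~\eqref{eq:cost},~\eqref{eq:combined}, Lemma~\ref{lem:sigma}, and $1-\kappa\le1+w\kappa$,
\[
 c_i\le0.1818w+0.3(4V-w^2)+(\varepsilon-0.284)w.
\]
The $c_i$ sum to $\E[1-\tau]=\varepsilon$. By Lemma~\ref{lem:moments}, the quantities $w$ sum to $\rho$ and the quantities $4V-w^2$ sum to at most $\rho^2$. Hence
\[
 \varepsilon\le0.1818\rho+0.3\rho^2+(\varepsilon-0.284)\rho<0.28397+(\varepsilon-0.284),
\]
a contradiction. Thus $\rho\ge0.716$. Finally, $\E[\ALG]=\rho\sum_i\E[X_iY_i]=\rho\,\E[X^*]$, which proves Theorem~\ref{thm:full}.

\section*{Declaration for the Use of AI}
This paper was written by an AI system. Its calculations were carried out without numerical software.

\appendix

\section{Supplementary Mean-only Analysis}\label{app:mean}

We prove Lemma~\ref{lem:tail}. Since $A_j=C_j=0$ when $L_j=0$, we may take $y_j=0.1+\beta L_j$ for all $j\ge2$, where $\beta=0.65$. Recall that $y_1=0.1+0.415$.

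\paragraph{Acceptances of rank one.}
For $2\le i<j$, use
\[
 (L_i-L_j)L_j^j\le\frac{L_i^{j+1}-L_j^{j+1}}{j+1},
\]
and collect the terms involving each window. The terms involving $L_2=L$ total at most $\beta\sum_{k\ge3}L^{k+1}/(k^3-k)$. For $j\ge3$ and $\lambda=L_j$, we have
\[
 \sum_{k>j}\frac{\lambda^{k+1}}{k^3-k}\le\frac{\lambda^{j+2}}{2j(j+1)},
\]
so the terms involving $L_j$ total at most
\[
 \frac{\lambda^j}{j(j-1)}\left(0.415-(2\beta-h)\lambda+\frac{\beta\lambda^2}{2}+\frac{\lambda(3\beta-2h-\beta\lambda)}{j+1}\right).
\]
The bracket is nonincreasing in $j$. At $j=3$ it equals $0.415-0.57\lambda+0.1625\lambda^2$, which is at most
\[
 q(\lambda)=0.415-0.57\lambda+0.207\lambda^2.
\]
Since $(\lambda^3q)'=\lambda^2(1-\lambda)(1.245-1.035\lambda)$, each $\lambda^jq(\lambda)$ with $j\ge3$ is nonnegative and nondecreasing on $[0,1]$. Therefore
\[
 \sum_{j\ge3}A_j\le\beta\sum_{k\ge3}\frac{L^{k+1}}{k^3-k}+q(L)\sum_{j\ge3}\frac{L^j}{j(j-1)}
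 =\frac{0.415}{6}L^3-\frac{L^4}{30}+\sum_{k\ge5}a_kL^k,
\]
where
\[
 a_k=\frac{0.052k^2+0.078k+0.54}{k(k-1)(k-2)(k-3)}>0.
\]
We have $a_5<0.0186$. At $L=1$ the whole expression equals $\beta/12+q(1)/2$, which gives $\sum_{k\ge6}a_k=0.02575$. This proves the first bound.

\paragraph{Acceptances of rank two.}
For $0\le\lambda\le L$ and $c,d>0$, we have
\begin{equation}\label{eq:cubic}
 \lambda^2(c-d\lambda)\le\min\Big\{\frac{Lc^2}{4d},\frac{4c^3}{27d^2}\Big\}.
\end{equation}
In $C_3$, the term with $i=1$ is nonnegative and $\ell_1\le\ell_2=1-L$. Since $2\beta-h/3>1.138$,
\[
 C_3\le\frac{1-L}{8}\,L_3^2\,(0.415+0.65L-1.138L_3).
\]
By the arithmetic--geometric mean inequality,
\[
 (1-L)(0.415+0.65L)^2<0.2754,\qquad (1-L)(0.415+0.65L)^3<0.2088.
\]
Thus~\eqref{eq:cubic} gives $C_3\le\min\{0.0076L,\,0.003\}$.

For $j\ge4$, write $\lambda=L_j$ and raise $y_1$ to $\max\{y_1,y_2\}$. This does not decrease $C_j$ and makes all its terms nonnegative. The average of $y_1,\ldots,y_{j-1}$ is then at most $0.1+c$, where
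\[
 c=\max\{0.65L,\,(0.415+1.3L)/3\}.
\]
Using $\ell_i\le1-\lambda$, $\sum_{i<j}\bar y_{ij}=\sum_{i<j}y_i$, and $\beta-h/8>0.589$, we obtain
\[
 C_j\le(1-\lambda)(\lambda/2)^{j-1}(c-0.589\lambda).
\]
The factor $(1-\lambda)\lambda^{j-3}$ is at most $1/4$ for $j=4$ and at most $4/27$ for $j\ge5$. As $\frac1{32}+\frac1{54}<\frac1{20}$, inequality~\eqref{eq:cubic} gives
\[
 \sum_{j\ge4}C_j\le\min\{0.0213\,Lc^2,\ 0.0214\,c^3\}.
\]
For $L\le1/2$, we have $c\le0.355$, so the first entry is at most $0.0027L$. The second entry is convex in $L$, below $0.001$ at $L=1/2$, and below $0.006$ at $L=1$. It is therefore at most $0.01L-0.004$ on $[1/2,1]$. Adding $C_3$ completes the proof.\qed

\section{Supplementary Full-information Analysis}\label{app:full}

\begin{proof}[Proof of Lemma~\ref{lem:shape}]
The case $\xi=0$ is trivial. Otherwise scale so that $\xi=1$ and $r(0)=1$, and put $q=(r(2)-1)/2\ge0$. Concavity gives $r(z)\ge1+qz$ on $[0,2]$ and $r(z)\le1+qz$ on $[2,7/2]$. Hence the integral is at most
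\[
 \int_0^{7/2}\frac{2-z}{1+qz}\,dz=\frac{(1+2q)\log(1+3.5q)-3.5q}{q^2},
\]
read as $7/8$ when $q=0$. It suffices to show that
\[
 \phi(q)=\frac{3.5q+1.1q^2}{1+2q}-\log(1+3.5q)
\]
is nonnegative. We have $\phi(0)=0$ and
\[
 \phi'(q)=\frac{q\,(0.45-4.1q+7.7q^2)}{(1+2q)^2(1+3.5q)}.
\]
So $\phi$ increases, then decreases until $q_0=(41+\sqrt{295})/154$, and then increases. Finally,
\[
 \phi(q_0)=0.84256\ldots-0.84250\ldots>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sigma}]
The right side minus the left side equals $wp_1+Vp_2$, where
\begin{align*}
 p_1&=(0.1818-0.3w)(1+w\kappa)-0.284(1-\kappa),\\
 p_2&=0.2+w-0.8w\kappa-2(1+w)\sigma^2(3-kw).
\end{align*}
This is affine in $V$, so it suffices to check two values of $V$ that enclose the stated range.

\paragraph{Case $w\le1/3$.}
Take $\sigma=0.183+0.3w$, and check $V=0$ and $V=0.358w$. Expanding and rounding coefficients down,
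\begin{align*}
 p_1&\ge0.0017-0.0263w+0.1437w^2-0.0426w^3-0.0643w^4-0.1047w^5\\
    &\ge0.0017-0.0263w+0.118w^2,\\
 p_1+0.358p_2&\ge0.0014+w(0.0121-0.097w+0.196w^2)+w^4(0.0855-0.1047w).
\end{align*}
Both quadratics have negative discriminant, so both expressions are positive.

\paragraph{Case $w\ge1/3$.}
Take $\sigma=0.28$, and check $V=w^2/2$ and $V=0.358w$. We have
\begin{align*}
 p_1+wp_2/2&\ge0.05684-0.24712w+0.23183w^2+0.09114w^3,\\
 p_1+0.358p_2&\ge-0.04+0.1348w+0.0177w^2-0.0912w^3.
\end{align*}
The first cubic is convex. At $w=0.425$ its value exceeds $0.0006$ and its slope lies in $(-0.001,0)$, so it is positive on $[1/3,0.716]$. The second cubic is concave on this interval and exceeds $0.003$ at both endpoints.
\end{proof}

\end{document}
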